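\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\MA}{\mathcal A}
\newcommand{\ME}{\mathcal E}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title[Disconnected extension spaces and toric Hilbert schemes]
{Disconnected extension spaces and toric Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We encode a circular system of linear relations in a Gale diagram of small rank. This disproves the extension space conjecture in every rank $r\geq 5$, with $67$ elements in rank five, and leaves rank four as the only undecided rank. It also gives configurations of $d+6$ points in dimension $d$ with disconnected flip graph and disconnected poset of subdivisions, and disconnected toric Hilbert schemes in every codimension at least five. Finally, we show that the toric Hilbert scheme of a monomial curve can be disconnected.
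\end{abstract}
\maketitle

\section*{Introduction}

Three spaces attached to a vector configuration were once expected to be connected: the extension space of its oriented matroid \cite{SZ}, the poset of its subdivisions \cite{BKS,Re}, and its toric Hilbert scheme \cite{PS,St}. Each has a connected part made of the objects induced by linear functionals. The question is whether every other object can be deformed into that part.

The answer is positive when the space of functionals has small dimension. The \emph{extension space conjecture} asserts that the extension space of a realizable oriented matroid of rank $r$ is homotopy equivalent to $S^{r-1}$, and Sturmfels and Ziegler \cite{SZ} proved it for $r\leq 3$. Azaola and Santos \cite{AS} proved that flips connect the triangulations of a point configuration of corank three, that is, of $d+4$ points in dimension $d$. Toric Hilbert schemes are irreducible in codimension two \cite{GP}.

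The known counterexamples lie well beyond these values. Mn\"ev and Richter-Gebert \cite{MRG} found disconnected extension spaces in rank four, but their oriented matroids are not realizable. Liu \cite{Liu} disproved the extension space conjecture by a probabilistic construction of corank three and very large rank. Santos found disconnected flip graphs \cite{Sa1}, the smallest in corank $10$ \cite{Sa4}, and disconnected toric Hilbert schemes, the smallest for a $6\times 26$ matrix, hence in codimension $20$ \cite{Sa3}. To our knowledge, the intermediate values have remained open. Our first result decides the extension space conjecture in all ranks but one.

\smallskip
\noindent\textbf{Theorem 1} [Theorem~\ref{extension}: Extension spaces from rank five on].
\textit{For every $r\geq 5$ there is an oriented matroid of rank $r$, realizable over $\QQ$, whose extension space is disconnected. In rank five there is one with $67$ elements.}
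\smallskip

It follows that flip graphs and posets of proper subdivisions can be disconnected in every corank at least five, see Corollary~\ref{baues}.

The second result concerns the toric Hilbert scheme $\Hilb_A$, which parametrizes the ideals with the same multigraded Hilbert function as the toric ideal $I_A$. These ideals were introduced by Arnold \cite{Ar} for a matrix $A$ with one row, so that $I_A$ defines a monomial curve. Santos' matrices have six rows, and as far as we know the connectedness problem in Arnold's setting had not been answered.

\smallskip
\noindent\textbf{Theorem 2} [Theorems~\ref{hilbert} and~\ref{curve}: Small codimension and monomial curves].
\textit{For every $r\geq 5$ there is a toric ideal of codimension $r$ whose toric Hilbert scheme is disconnected. There is also a monomial curve whose toric Hilbert scheme is disconnected.}
\smallskip

The method resembles that of the encoding theorems of Petrovi\'c, Thoma and Vladoiu \cite{PTV2}. They prescribe the Gale diagram first, giving each piece of the input its own bouquet, and they use mixed bouquets to control the fibers, an idea we borrow for toric Hilbert schemes. We encode a system of relations $\rho=\rho'+\rho''$ in which every vector occurs on a left hand side. Each relation receives its own linear forms, which make the plane of the relation a flat. If all the vectors are declared positive, then none of them can be the first to change sign. This locking mechanism is due to Santos, who used locally acyclic orientations without reversible edges \cite{Sa1,Sa3}. The new point is that the encoding needs no more than five dimensions, however large the system is. A generic projection to dimension four creates no new intersections between the planes, and a fifth coordinate determines the signs on all other flats.

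Section~\ref{sec:prelim} collects the terminology and what we need about bouquets. Section~\ref{sec:encoding} contains the encoding, which is applied to extension spaces in Section~\ref{sec:extension} and to toric Hilbert schemes in Section~\ref{sec:hilbert}.

\section{Arrangements, bouquets and fibers}\label{sec:prelim}

An \emph{arrangement} $\MA$ is a finite family of nonzero linear forms spanning $(\RR^r)^*$. It defines a realizable oriented matroid of rank $r$. A \emph{flat} is the common kernel of a subfamily, and a \emph{vertex} is a vector spanning a one-dimensional flat. Vertices, up to positive scalars, are the cocircuits of the oriented matroid. All sign functions below are odd and constant on rays.

\begin{Theorem}[Las Vergnas, see {\cite[Section 7.1]{OM}}]\label{lasvergnas}
The rank-preserving single element extensions of the oriented matroid of $\MA$ correspond bijectively to the functions $\sigma$ from vertices to $\{+,0,-\}$ that agree, on each two-dimensional flat, with the sign of some linear form. The new element lies in the closure of the set of forms vanishing at a vertex $y$ if and only if $\sigma(y)=0$. It is a loop if and only if $\sigma=0$.
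\end{Theorem}

Such functions are called \emph{localizations}. The nonzero ones form a poset $\ME(\MA)$ under the pointwise order given by $0<+$ and $0<-$. Its order complex is the \emph{extension space}.

Now let $A$ be an integer matrix with $\Ker_\ZZ(A)\cap\NN^n=\{0\}$, and grade $K[x_1,\dots,x_n]$ by its columns, where $K$ is algebraically closed. A \emph{fiber} is the set of all monomials of a given degree in $\NN A$. We identify $\Ker_\ZZ(A)$ with a full lattice $L\subset\RR^r$, so $r$ is the codimension of $I_A$. The embedding $g=(g_1,\dots,g_n)\colon L\to\ZZ^n$ is given by linear forms $g_i$, the \emph{Gale vectors}. The fiber of $x^u$ consists of the monomials $x^{u+g(z)}$ with $z\in Q(u)\cap L$, where
\[
Q(u)=\{z\in\RR^r: g_i(z)\geq -u_i \text{ for all } i\}.
\]

Following \cite{PTV1,PTV2}, a non-free \emph{bouquet} is a maximal class of proportional nonzero Gale vectors. It is \emph{mixed} if it contains two vectors with opposite directions. We write $u=u^+-u^-$ for the decomposition into positive and negative parts.

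\begin{Lemma}\label{mixed}
Suppose that one Gale vector from each mixed bouquet of $A$ gives an arrangement $\MA$.
\begin{enumerate}
\item If a vertex $v$ of $\MA$ is a primitive vector of $L$, then $\{x^{g(v)^-},x^{g(v)^+}\}$ is a fiber.
\item Let $v_1,v_2,v_3\in L$ be pairwise nonparallel vertices in a two-dimensional flat $F$, satisfying a linear relation with positive coefficients. Then some fiber is contained in the ideal $(x^{g(v_1)^-},x^{g(v_2)^-},x^{g(v_3)^-})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Put $u=g(v)^-$. The mixed bouquets vanishing at $v$ force every point of $Q(u)$ to have the form $kv$. A mixed bouquet not vanishing at $v$ forces $0\leq k\leq 1$.

(2) Write $k_1v_1+k_2v_2+k_3v_3=0$ with integers $k_l\geq 3$. Let $\Delta$ be the triangle with corners $0$, $k_1v_1$, $k_1v_1+k_2v_2$, and put $u_i=-\min_\Delta g_i$. The mixed bouquets vanishing on $F$ give $Q(u)\subset F$. For each $l$ some mixed bouquet vanishes at $v_l$ but not on $F$, and it supplies the inequality of the corresponding edge. Hence $Q(u)=\Delta$.

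A point $z\in\Delta\cap L$ has barycentric coordinate at least $1/3$ at some corner. If $k_lv_l$ is the edge leaving that corner, then $z+v_l\in\Delta$. Thus $u+g(z)+g(v_l)\geq 0$, and $x^{g(v_l)^-}$ divides $x^{u+g(z)}$.
\end{proof}

\begin{Example}
On $L=\ZZ^2$ take the Gale vectors $(1,0),(0,1),(1,1)$, with variables $x_1,x_2,x_3$, and their negatives, with variables $y_1,y_2,y_3$. The vertices $(1,0),(-1,1),(0,-1)$ add up to zero and give the ideal $(y_1y_3,\,x_1y_2,\,x_2x_3)$. It contains the fiber $\{y_1y_2y_3,\ x_1x_3y_2,\ x_2x_3y_1\}$.
\end{Example}

A homogeneous ideal is \emph{$A$-graded} if the quotient by it has dimension one in each degree of $\NN A$. For a monomial ideal this means that each fiber has exactly one \emph{standard} monomial, that is, one monomial outside the ideal. Initial ideals of $I_A$ with respect to term orders are examples. Two monomial $A$-graded ideals differ by a \emph{flip} if they are the two initial ideals of an $A$-graded ideal generated by monomials and one binomial from the Graver basis of $A$.

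\begin{Theorem}[Maclagan and Thomas \cite{MT}]\label{mt}
The scheme $\Hilb_A$ is connected if and only if any two monomial $A$-graded ideals are joined by a sequence of flips.
\end{Theorem}

\section{Encoding a circular system of relations}\label{sec:encoding}

This section has three steps. We write down the relations, project them into a hyperplane of $\RR^r$, and choose an arrangement in which their planes are flats. Proposition~\ref{signs} records the outcome. Throughout we fix $r\geq 5$ and an integer $m$ with $2^m\geq r+2$.

\subsection{The relations}

Put $\nu=2^m-1$. Let $\Lambda$ be the space of vectors with coordinate sum zero in the rational vector space with basis $e_i$, $i\in\ZZ/\nu$. For $i\in\ZZ/\nu$ and $j\in\ZZ/m$ we call
\[
\rho(i,j)=e_{i+2^j}-e_i
\]
an \emph{arc}. The arcs span $\Lambda$, their sum is zero, and
\begin{equation}\label{relation}
\rho(i,j+1)=\rho(i,j)+\rho(i+2^j,j).
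\end{equation}
No two arcs are parallel. Indeed, the numbers $1,2,\dots,2^{m-1}$ are distinct modulo $\nu$, and no sum of two of them is divisible by $\nu$, since $m\geq3$.

Let $P(i,j)\subset\Lambda$ be the plane of vectors supported on the triangle $\{i,\,i+2^j,\,i+2^{j+1}\}$. Its \emph{positive cone} is generated by the two summands in \eqref{relation}, and it contains all three arcs of the plane. These arcs determine $(i,j)$, so we have $m\nu$ distinct planes. Any two meet in zero or in the line of a common arc.

\begin{Example}\label{paley}
For $r=5$ we take $m=3$. The arcs are the $21$ arcs $i\to i+1$, $i\to i+2$, $i\to i+4$ of the Paley tournament on $\ZZ/7$. The $21$ relations come from $2=1+1$, $4=2+2$ and $1=4+4$.
\end{Example}

\subsection{The projection}

For use in Section~\ref{sec:extension} we create one additional intersection on purpose. The vectors
\[
w=\rho(0,0)+2\rho(1,0),\qquad w'=10\rho(3,0)+20\rho(4,0)
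\]
lie in the positive cones of $P(0,0)$ and $P(3,0)$. Put
\[
q=w'-w=e_0+e_1-2e_2-10e_3-10e_4+20e_5.
\]
If $q\in P+P'$ for two of our planes, then their triangles partition $\{0,\dots,5\}$ and the entries of $q$ add up to zero on each part. This forces $\{P,P'\}=\{P(0,0),P(3,0)\}$.

We have $\dim\Lambda/\QQ q=\nu-2\geq r-1\geq 4$. A generic surjection $\Lambda/\QQ q\to\QQ^{r-1}$ is therefore injective on the image of every $P+P'$. Fix one, and let $p\colon\Lambda\to\QQ^{r-1}$ be the induced map.

We regard $\RR^{r-1}$ as the hyperplane $\omega=0$ of $\RR^r$, where $\omega$ is the last coordinate, and call its subsets \emph{horizontal}. The last unit vector is denoted by $\mathbf e$. The real spans of the images $p(P(i,j))$ are the \emph{marked planes}, and they inherit positive cones. By the choice of $p$:
\begin{equation}\label{meet}
\parbox{0.85\textwidth}{\itshape Two marked planes meet either in zero or in a line spanned by a vector that belongs to both positive cones.}
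\end{equation}
That vector is the image of a common arc, or it is $p(w)=p(w')$. The images of the arcs are still pairwise nonparallel, since no combination of two arcs has six nonzero entries.

\subsection{The arrangement}

Put $u_1=w$ and choose arcs $u_2,\dots,u_{r-1}$ so that the $p(u_k)$ form a basis of $\RR^{r-1}$. Let $f_1,\dots,f_{r-1}$ be the dual basis, extended by $f_k(\mathbf e)=0$. We call these the \emph{frame forms}. To each marked plane $W$ we \emph{attach} $r-2$ generic rational forms from its annihilator $W^\perp\subset(\RR^r)^*$. Let $\MA_0$ consist of the frame forms and all attached forms. It has $m\nu(r-2)+r-1$ members, which is $67$ in Example~\ref{paley}.

\begin{Lemma}\label{generic}
Any $r-2$ members of $\MA_0$ are linearly independent, and $\MA_0$ is an arrangement. Its horizontal flats of dimension at least two are exactly the marked planes.
\end{Lemma}

\begin{proof}
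Let $S$ be a set of at most $r-2$ members. Call $S$ \emph{exceptional} if $|S|=r-2$ and there is a marked plane $W$ such that each member of $S$ is attached to $W$ or is a frame form vanishing on $W$. We claim that $S$ is then a basis of $W^\perp$, and that in all other cases $S\cup\{\omega\}$ is independent. These are finitely many Zariski open conditions on the attached forms, so it suffices to satisfy each one separately.

In the exceptional case, extend the frame forms in $S$ to a basis of $W^\perp$. In the other cases we work modulo $\omega$. There the frame forms are independent, and the spaces $U_W=W^\perp/\RR\omega$ are distinct and have dimension $r-3$. List the frame forms of $S$ first, and choose its attached forms one at a time, each outside the span of its predecessors. This can fail only at position $r-2$, for a form attached to some $W$, and only if the predecessors span $U_W$. As $S$ is not exceptional, one predecessor is a frame form outside $U_W$ or is attached to another plane. In the latter case we choose it outside $U_W$. This proves the claim.

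A flat is horizontal exactly when $\omega$ lies in the span of the forms defining it, so the claim gives the assertion about flats. Finally, the forms attached to $W$ span $W^\perp$, which contains $\omega$. Together with the frame forms they span $(\RR^r)^*$.
\end{proof}

Each arc $\rho$ lies in more than one of the planes $P(i,j)$, so $p(\rho)$ is a vertex of $\MA_0$.

\begin{Proposition}\label{signs}
There is a sign function $\tau\colon\RR^r\setminus\{0\}\to\{+,-\}$ such that:
\begin{enumerate}
\item $\tau(z)$ is the sign of $\omega(z)$ whenever $\omega(z)\neq0$;
\item $\tau(p(\rho))=+$ for every arc $\rho$;
\item on every flat of $\MA_0$ of dimension at most two, $\tau$ is the sign function of a total order of that real vector space.
\end{enumerate}
\end{Proposition}

\begin{proof}
Order each marked plane lexicographically with respect to the two generators of its positive cone. By \eqref{meet} these orders agree on intersections, so they define $\tau$ on the union of the marked planes, and (2) holds. Orient all other horizontal lines arbitrarily, and define $\tau$ elsewhere by (1). By Lemma~\ref{generic}, a two-dimensional flat that is not marked contains exactly one horizontal line. On such a flat $\tau$ orders vectors first by $\omega$ and then by the orientation of that line. This proves (3).
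\end{proof}

\section{Extension spaces in rank at least five}\label{sec:extension}

On the vertices of $\MA_0$, the function $\tau$ is a localization that is positive on all arcs. However, it lies above the sign of $\omega$ in $\ME(\MA_0)$, and so it is connected to the linear forms. We remove this connection by lifting the marked planes slightly out of the horizontal hyperplane. The vectors $w$ and $w'$ then separate, and a localization vanishing on the arcs is forced to vanish everywhere.

\begin{Theorem}\label{extension}
For every $r\geq5$ there is a rational arrangement in $\RR^r$ whose extension space has at least three connected components. For $r=5$ there is one with $67$ members.
\end{Theorem}

\begin{proof}
\textbf{Step 1: the lift.} Choose a linear form $h\colon\Lambda\to\QQ$ with $h(q)=1$. For rational $\varepsilon>0$ put
\[
p_\varepsilon(x)=p(x)+\varepsilon h(x)\mathbf e .
\]
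For a marked plane $W$ coming from $P$, let $W_\varepsilon$ be the span of $p_\varepsilon(P)$. Choose a rational form $h_W$ on $\RR^r$ with $h_W(\mathbf e)=0$ and $h_W\circ p=h$ on $P$. Replace each form $b$ attached to $W$ by
\[
b_\varepsilon=b-\varepsilon\, b(\mathbf e)\,h_W,
\]
which vanishes on $W_\varepsilon$. Keep the frame forms, and call the result $\MA_\varepsilon$.

For small $\varepsilon$ this is an arrangement in which any $r-2$ members are independent. Hence the $W_\varepsilon$ are distinct flats, and every $p_\varepsilon(\rho)$ is a vertex. The frame forms cut out the vertex $\mathbf e$ and the two-dimensional flats
\[
N_k=\RR p(u_k)+\RR\mathbf e,\qquad k=1,\dots,r-1.
\]
No $W_\varepsilon$ contains $\mathbf e$. Each of $p_\varepsilon(w)$ and $p_\varepsilon(w')$ lies on $N_1$ and on some $W_\varepsilon$, so both are vertices. They differ by $\varepsilon\mathbf e$, so they span $N_1$. Define
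\[
X=\{\sigma\in\ME(\MA_\varepsilon):\ \sigma(p_\varepsilon(\rho))=+\text{ for all arcs }\rho\}.
\]

\textbf{Step 2: $X$ is nonempty for suitable $\varepsilon$.} Let $\varepsilon\to0$ along a sequence on which the underlying matroid of $\MA_\varepsilon$ is constant, so that flats can be followed along the sequence. After passing to a subsequence, each one-dimensional flat is spanned by unit vectors $\pm y_\varepsilon$ converging to $\pm y_0$. Set $\sigma(\pm y_\varepsilon)=\tau(\pm y_0)$.

A two-dimensional flat $F_\varepsilon$ is the kernel of $r-2$ members of $\MA_\varepsilon$. These remain independent at $\varepsilon=0$, so $F_\varepsilon$ converges to a two-dimensional flat $F_0$ of $\MA_0$. The unit vertices of $F_\varepsilon$ converge to finitely many nonzero vectors of $F_0$. By Proposition~\ref{signs}(3), those with $\tau=+$ generate a pointed cone. So there is a linear form $\ell$ on $\RR^r$ whose sign equals $\tau$ on all these limits. For small $\varepsilon$, the sign of $\ell$ then equals $\sigma$ on the vertices of $F_\varepsilon$.

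There are finitely many flats, so $\sigma$ is a localization for all small $\varepsilon$ in the sequence. It lies in $X$ by Proposition~\ref{signs}(2). Fix such an $\varepsilon$.

\smallskip
\textbf{Step 3: $X$ is a union of components.} An element above a member of $X$ is clearly in $X$. Let $\sigma$ be a localization below a member of $X$, so that it takes only the values $0$ and $+$ on the lifted arcs. Suppose it vanishes on one of them. We show that $\sigma=0$.

On each $W_\varepsilon$, the function $\sigma$ is the sign of a linear form. By \eqref{relation}, if it vanishes at the arc with index $(i,j+1)$, then it vanishes at the arcs with indices $(i,j)$ and $(i+2^j,j)$. The first implication reaches every $j\in\ZZ/m$ without changing $i$, and the second leads from $(i,1)$ to $(i+1,0)$. Therefore $\sigma$ vanishes on all arcs, and hence on all vertices of all the $W_\varepsilon$.

In particular $\sigma$ vanishes at $p_\varepsilon(w)$ and $p_\varepsilon(w')$. So it vanishes on $N_1$, and $\sigma(\mathbf e)=0$. Since $N_k$ is spanned by the vertices $\mathbf e$ and $p_\varepsilon(u_k)$, it vanishes on every $N_k$.

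Complete the frame forms to a basis $B\subset\MA_\varepsilon$. The common kernel of any $r-1$ members of $B$ lies in some $N_k$. By Theorem~\ref{lasvergnas}, the new element is in the closure of $B\setminus\{b\}$ for every $b\in B$. Its fundamental circuit thus contains no element of $B$. So it is a loop and $\sigma=0$, which is not an element of $\ME(\MA_\varepsilon)$.

\smallskip
Consequently $X$ and $-X$ are disjoint nonempty unions of components. The lifted arcs add up to zero, so the sign of a nonzero linear form belongs to neither.
\end{proof}

The Lawrence polytope with Gale diagram $\MA\cup-\MA$ has corank $r$, and all its bouquets are mixed. Its poset of proper polyhedral subdivisions is isomorphic to $\ME(\MA)$, up to reversing the order \cite{Sa2,HRS}. Every subdivision is refined by a triangulation, and in corank greater than one two triangulations that differ by a flip refine a common proper subdivision. This gives the following.

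\begin{Corollary}\label{baues}
For every $r\geq5$ there is a point configuration of corank $r$ whose poset of proper subdivisions and whose flip graph are disconnected. For $r=5$ there is one with $134$ points in dimension $128$.
\end{Corollary}

\section{Toric Hilbert schemes}\label{sec:hilbert}

We first isolate the obstruction to connectedness. It involves only finitely many fibers, which will let us transfer it to monomial curves.

\begin{Definition}
A \emph{lock} for a monomial $A$-graded ideal $M$ is a finite nonempty family of distinct two-element fibers $\{\mu_\rho,\mu'_\rho\}$, with $\mu_\rho\in M$ and $\gcd(\mu_\rho,\mu'_\rho)=1$, such that:
\begin{enumerate}
\item for each $\rho$, some fiber is contained in the ideal $(\mu'_\rho)+(\mu_\pi:\pi\neq\rho)$;
\item $\prod_\rho\mu_\rho^{k_\rho}=\prod_\rho(\mu'_\rho)^{k_\rho}$ for some positive integers $k_\rho$.
\end{enumerate}
\end{Definition}

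\begin{Proposition}\label{lock}
If some monomial $A$-graded ideal has a lock, then $\Hilb_A$ is disconnected.
\end{Proposition}

\begin{proof}
Let $M_1$ be a monomial $A$-graded ideal containing every $\mu_\rho$, and let $M_2$ differ from it by a flip. Both are initial ideals of an ideal $J$ generated by monomials and one binomial $f$. Since $\mu_\rho$ and $\mu'_\rho$ are coprime, $J$ is spanned by a monomial in their degree unless $f=\pm(\mu_\rho-\mu'_\rho)$. So $M_1$ and $M_2$ differ on at most one fiber of the lock. If they differed on one, $M_2$ would contain a whole fiber by (1). Thus $M_2$ contains every $\mu_\rho$ as well.

By (2), no term order has $\mu_\rho>\mu'_\rho$ for all $\rho$. Hence no sequence of flips leads from the given ideal to an initial ideal of $I_A$, and Theorem~\ref{mt} applies.
\end{proof}

To obtain an $A$-graded ideal from $\tau$, we need every fiber to have a largest point with respect to $\tau$. We achieve this by refining the lattice while keeping its horizontal part fixed.

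\begin{Theorem}\label{hilbert}
For every $r\geq5$ there is a positively graded toric ideal $I_A$ of codimension $r$ for which some monomial $A$-graded ideal has a lock. In particular, $\Hilb_A$ is disconnected.
\end{Theorem}

\begin{proof}
\textbf{Step 1: the lattice.} Scale the members $b_1,\dots,b_N$ of $\MA_0$ to be integral. A \emph{box} is a polytope
\[
\{z\in\RR^r:-\alpha_i\leq b_i(z)\leq\beta_i\text{ for all }i\},\qquad(\alpha,\beta)\in\NN^{2N}.
\]
Call it \emph{wide} if its points in $\ZZ^{r-1}$ are not all contained in one horizontal flat. By Dickson's lemma there are wide boxes $B_1,\dots,B_t$ such that every wide box contains one of them.

Let $F_k$ be the smallest flat containing $B_k\cap\ZZ^{r-1}$. It is not horizontal. A form $b_i$ that does not vanish on $F_k$ is nonconstant on $B_k\cap\ZZ^{r-1}$, because this set contains $0$. The barycenter of the set is therefore an interior point of $B_k\cap F_k$ relative to $F_k$. Hence $B_k$ contains a nonempty open subset of $F_k$ on which $\omega>0$.

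Fix $y\in F_k\cap\ZZ^r$ with $\omega(y)\neq0$. For every large prime $\ell$, that open subset contains $z/\ell$ and $(z+y)/\ell$ for some $z\in\ZZ^r$, and $\ell$ does not divide both $\omega(z)$ and $\omega(z+y)$. So we can choose distinct primes $\ell_k$ and points $a_k\in B_k$ with
\[
\omega(a_k)>0,\qquad \ell_ka_k\in\ZZ^r,\qquad \omega(a_k)\notin\ZZ .
\]
Put $L=\ZZ^r+\sum_k\ZZ a_k$. If $z+\sum n_ka_k$ is horizontal, with $z\in\ZZ^r$, then $\ell_k$ divides $n_k$ for every $k$. Thus the horizontal part of $L$ is still $\ZZ^{r-1}$.

\smallskip
\textbf{Step 2: the matrix.} Choose a basis $c_1,\dots,c_r$ of the dual lattice of $L$ in which $c_1$ is a positive multiple of $\omega$. After adding large multiples of $c_1$ to the others, we have $c_j(a_k)>0$ for all $j,k$. With $D=\prod\ell_k$, take as Gale vectors
\[
Db_1,\ -Db_1,\ \dots,\ Db_N,\ -Db_N,\ c_1,\ \dots,\ c_r .
\]
They embed $L$ in $\ZZ^{2N+r}$. The image is saturated because the $c_j$ form a basis, and it has no nonzero nonnegative vector because the $b_i$ span. It is therefore the kernel of a matrix $A$ with $I_A$ positively graded of codimension $r$. The mixed bouquets of $A$ give the arrangement $\MA_0$.

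\smallskip
\textbf{Step 3: the ideal.} Call $x^u$ standard if $\tau(z)=-$ for every nonzero $z\in Q(u)\cap L$. Divisors of standard monomials are standard, so the other monomials span an ideal $M$. Since $\tau$ is odd, each fiber has at most one standard monomial.

Given a fiber, choose $x^u$ in it such that $\omega\leq0$ on $Q(u)\cap L$. Let $Z$ be the set of horizontal points of $Q(u)\cap L$, so $0\in Z\subset\ZZ^{r-1}$. Suppose that $Z$ lies in no horizontal flat. Then the smallest box containing $Z$ is wide, so it contains some $a_k$. This box satisfies the inequalities of $Q(u)$ given by the $\pm Db_i$, and $c_j(a_k)>0$ for all $j$. Hence $a_k\in Q(u)$, contradicting $\omega(a_k)>0$.

So $Z$ lies in a horizontal flat. By Lemma~\ref{generic} and Proposition~\ref{signs}(3), $\tau$ orders this flat totally. Let $z_0$ be the largest point of $Z$. Then $\tau(z-z_0)=-$ for all other $z\in Q(u)\cap L$, so $x^{u+g(z_0)}$ is standard. Thus $M$ is $A$-graded.

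\smallskip
\textbf{Step 4: the lock.} For an arc $\rho$ let $v_\rho$ be the primitive vector of $L$ on the ray of $p(\rho)$, and put
\[
\mu_\rho=x^{g(v_\rho)^-},\qquad \mu'_\rho=x^{g(v_\rho)^+}.
\]
These form distinct two-element fibers by Lemma~\ref{mixed}(1), and $\mu_\rho\in M$ because $\tau(v_\rho)=+$. By \eqref{relation} every arc is a sum $\rho=\rho'+\rho''$ of two others whose images span a marked plane. Lemma~\ref{mixed}(2), applied to $-v_\rho,v_{\rho'},v_{\rho''}$, gives a fiber contained in $(\mu'_\rho,\mu_{\rho'},\mu_{\rho''})$. This is condition (1) for a lock. Condition (2) holds because the arcs add up to zero.
\end{proof}

\begin{Remark}
The proof is unchanged if Gale vectors are repeated. The construction in \cite[Theorem 4.2]{PTV2} replaces a positively graded matrix by a $0/1$ matrix with the same Gale vectors, each repeated several times. So $I_A$ in Theorem~\ref{hilbert} can be taken to be the toric ideal of a hypergraph.
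\end{Remark}

\begin{Theorem}\label{curve}
There is a matrix $A'$ with one row, whose entries are the minimal generators of a numerical semigroup, such that $\Hilb_{A'}$ is disconnected.
\end{Theorem}

\begin{proof}
Take $A$ and $M$ from the proof of Theorem~\ref{hilbert}. Each variable is alone in its fiber. Otherwise some nonzero $z\in L$ would be annihilated by all but at most one of the $b_i$, and so would lie in all but at most one of the marked planes. This is impossible, since the images of $P(0,0)$ and $P(2,0)$ meet in zero, as do those of $P(1,0)$ and $P(3,0)$.

As the grading is positive, we may assume $A\in\NN^{d\times n}$. For $\delta\in\NN^d$ let $|\delta|$ be the sum of its entries. Choose $s$ such that $|\delta|\leq s$ for the columns of $A$ and for the degrees of all fibers used by the lock, including those in its condition (1). Put $e=(s+1)^d$ and
\[
\varphi(\delta)=e|\delta|+\sum_{i=1}^d\delta_i(s+1)^{i-1}.
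\]
Call $\delta\in\NN A$ \emph{low} if $|\delta|\leq s$. The values of $\varphi$ on low degrees are smaller than $(s+1)e$ and pairwise incongruent modulo $e$. Its other values on $\NN A$ are at least $(s+1)e$. Let $Y$ be the set of integers in $[se,(s+1)e)$ that are not congruent modulo $e$ to $\varphi(\delta)$ for any low $\delta$.

Give the old variables the degrees obtained by applying $\varphi$. Add a variable $x_0$ of degree $e$, and a variable $y_j$ of degree $j$ for each $j\in Y$. This defines $A'$, all of whose entries are at least $e$.

A monomial of degree less than $(s+1)e$ is either a variable $y_j$, or a power of $x_0$ times an old monomial of low degree. This has three consequences. First, each fiber of $A$ of low degree is also a fiber of $A'$. Second, every variable is alone in its fiber, so the entries of $A'$ are distinct minimal generators. Third, the set $Y\cup\{\varphi(\delta):\delta\text{ low}\}$ consists of the least elements of $\NN A'$ in the $e$ residue classes modulo $e$.

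Now consider the monomials $x_0^ky_j$ and $x_0^k\mu$, where $k\geq0$, $j\in Y$, and $\mu$ is a standard monomial of $M$ of low degree. This set is closed under taking divisors, and it has exactly one member in each degree of $\NN A'$. Its complement spans a monomial $A'$-graded ideal $M'$, which agrees with $M$ on all fibers of low degree. The lock for $M$ is therefore a lock for $M'$, and Proposition~\ref{lock} completes the proof.
\end{proof}

\begin{Remark}
The hypothesis $r\geq5$ is needed for \eqref{meet}. For $r=4$ the marked planes would lie in a space of dimension three, where any two of them meet and their orders may conflict. We do not decide the extension space conjecture in rank four, flip connectivity in corank four, or the connectedness of toric Hilbert schemes in codimensions three and four. Also, unlike the example in \cite{Liu}, our oriented matroids are not uniform.
\end{Remark}

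\end{document}
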